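\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\sign}{\operatorname{sign}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The Seifert forms in a concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In higher dimensions, knots with algebraically concordant Seifert forms are concordant. We show that in the classical dimension there are algebraically concordant Seifert forms $V_1$ and $V_2$ such that no knot with form $V_1$ is concordant, even topologically, to any knot with form $V_2$.

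More generally, for every genus one knot $K$ that is not algebraically slice, we determine which S-equivalence classes occur among the knots concordant to $K$. In particular, two such knots can be concordant only if they are S-equivalent.

Finally, we show that if a connected sum of such knots is slice, then its summands cancel in pairs up to S-equivalence. If no two summands cancel, the concordance genus of the sum equals its genus.
\end{abstract}

\maketitle

\section{Introduction and basic results}

Seifert matrices carry two standard equivalence relations. Matrices of isotopic knots are S-equivalent, and matrices of concordant knots are algebraically concordant. The second relation is much coarser. It depends only on rational congruence classes, while S-equivalence retains integral information such as ideal classes and the homology of branched covers. This paper shows that concordance can preserve the integral information too.

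\subsection*{Algebraic concordance and realization}

Levine \cite{le1} proved that in higher odd dimensions algebraic concordance implies concordance. Casson and Gordon \cite{cg1,cg2} showed that this fails in $S^3$. Livingston \cite{li2} and T.~Kim \cite{ki} later showed that every Seifert form with nontrivial Alexander polynomial is shared by infinitely many concordance classes. Livingston \cite{li3} also built algebraically slice knots of 4--ball genus one that are not concordant to any knot with a small Seifert matrix.

These results are proved by choosing knots carefully. They leave open the possibility that, for given forms, some other choice of knots would be concordant. The following question appears in the K3 problem list \cite{k3} and is quoted here from memory. We know of no earlier answer.

\begin{question}\label{question}
Are there algebraically concordant Seifert forms $V_1$ and $V_2$ for which there are no concordant knots $K_1$ and $K_2$ having these forms?
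\end{question}

The answer is yes, in both the smooth and the topological category.

\begin{theorem}\label{answer}
The Seifert matrices
$$\begin{pmatrix}3&2\\1&3\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&1\\0&7\end{pmatrix}$$
are algebraically concordant, but no knot having the first is concordant to a knot having the second. There are arbitrarily large finite sets of algebraically concordant Seifert matrices, no two of which belong to concordant knots.
\end{theorem}

\subsection*{Genus one knots}

Write $A_V$ and $A_K$ for the integral Alexander modules of a Seifert matrix $V$ and a knot $K$, equipped with their Blanchfield forms.

\begin{definition}
We call $A_U$ a \emph{reduction} of $A_V$ if it is isometric to $N^\perp/N$ for some submodule $N\subset A_V$ with $N\subset N^\perp$.
\end{definition}

Theorem \ref{answer} is a consequence of our main result.

\begin{theorem}\label{main}
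Let $K$ be a genus one knot that is not algebraically slice, and let $V$ be a Seifert matrix of any size. Then $K$ is concordant to a knot with a Seifert matrix S-equivalent to $V$ if and only if $A_K$ is a reduction of $A_V$.
\end{theorem}

\begin{corollary}\label{cor}
Let $K$ be as in Theorem \ref{main} and let $J$ be concordant to $K$.
\begin{enumerate}
\item If $\Delta_J$ has degree two, then $J$ is S-equivalent to $K$.
\item If $A_J$ is a cyclic module, then so is $A_K$.
\end{enumerate}
\end{corollary}

As one application, there is a Seifert matrix such that no knot having it is concordant to its own reverse (Example \ref{reverse}). The method also applies to connected sums. Recall that the concordance genus $g_c(K)$ is the least genus of a knot concordant to $K$.

\begin{theorem}\label{sums}
Let $K=K_1\#\cdots\#K_r$, where each $K_i$ has genus one and is not algebraically slice. Say that $K_i$ and $K_j$, for $i\ne j$, \emph{cancel} if $K_i$ is S-equivalent to $-K_j$.
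\begin{enumerate}
\item If $K$ is slice, then the summands can be partitioned into cancelling pairs.
\item If no two summands cancel, then $\Delta_K$ divides the Alexander polynomial of every knot concordant to $K$. In particular, $g_c(K)=r$.
\end{enumerate}
\end{theorem}

The difficulty in Question \ref{question} is that neither knot is ours to choose. One of them can be eliminated by the idea behind \cite[Theorem 4.1]{li3}. Suppose that $K$ is concordant to an unknown knot $J$. Two characters on the concordance that agree on $J$ give the same Casson--Gordon invariant of $K$. The invariants of $K$ are therefore constant on the cosets of a subgroup $M_0$, which measures the part of the homology of $K$ that $J$ fails to carry.

In \cite{li3} the knot $K$ is then built to violate this condition. We need every knot with the given form to violate it, and this takes two further steps. First, we allow cyclic covers of all degrees and average the invariant so that it does not depend on the degree. Then \emph{every} character of prime power order extends over the concordance, not only those in a metabolizer for a fixed cover. Second, for genus one knots the averaged invariant still determines self-linking numbers in each branched cover. Since linking forms are nonsingular, $M_0$ must vanish at every odd prime.

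The second step is where the genus is used. The hypothesis holds automatically for a knot with one of the matrices of Theorem \ref{answer}. We do not settle the variant of Question \ref{question} in which \emph{both} forms are prescribed only up to S-equivalence.

\subsection*{References and conventions}

Knots are oriented, and $-K$ is the reverse of the mirror image of $K$. Our obstructions apply to locally flat concordances, using \cite{fq}, and our constructions are smooth. Thus all results hold in both categories.

The invariant of Section \ref{cgsec} is a variant of those of Casson and Gordon. For related eta invariants see Letsche \cite{let} and Friedl \cite{fr}, and for averaged signatures see \cite{cot,co}. The use of the linking form to control Casson--Gordon invariants of all knots with given homology is due to Livingston and Naik \cite{ln}. Earlier computations for genus one knots were made by Gilmer \cite{gi} and Naik \cite{na}.

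\section{Algebraic relations among Seifert forms}

Let $\Lambda=\Z[t,t^{-1}]$. For an abelian group $B$ we abbreviate $B\otimes\Q$ to $\Q B$.

\subsection{Blanchfield forms and S-equivalence}

The module $A_V$ is presented by $tV-V^T$. It has no $\Z$--torsion, $t-1$ acts invertibly on it, and it carries a nonsingular hermitian form $\beta$ with values in $\Q(t)/\Lambda$; see \cite{le2,tr}.

The values of $\beta$ lie in the submodule $\mathcal S\subset\Q(t)/\Lambda$ of fractions $f/g$ with $f,g\in\Lambda$ and $g(1)=\pm1$. By Gauss's lemma, $\mathcal S$ injects into $\Q(t)/\Q\Lambda$. We may therefore regard $\beta$ as the restriction to $A_V$ of the rational Blanchfield form on $\Q A_V$. In particular, $A_V/N^\perp$ has no $\Z$--torsion for any submodule $N$.

\begin{theorem}[Trotter \cite{tr}]\label{trotter}\
\begin{enumerate}
\item Two Seifert matrices are S-equivalent if and only if their Blanchfield forms are isometric. Every S-equivalence class contains a matrix, possibly empty, of nonzero determinant.
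\item Let $V$ be a Seifert form of nonzero determinant on a free abelian group $H$. Put $\omega=V-V^T$ and define $\gamma\colon H\to H$ by $V(x,y)=\omega(\gamma x,y)$. Then
$$A_V=H[\gamma^{-1},(1-\gamma)^{-1}]\subset\Q H,\qquad t=1-\gamma^{-1}.$$
The form $\beta$ is determined by $\omega$ and $t$, and a $\Q\Lambda$--submodule of $\Q H$ has the same orthogonal complement for $\beta$ as for $\omega$.
\item S-equivalent matrices with the same prime determinant are congruent over $\Z$.
\end{enumerate}
\end{theorem}

The next lemma shows that Corollary \ref{cor} follows from Theorem \ref{main}.

\begin{lemma}
Suppose that $A_U$ is a reduction of $A_V$. If $\deg\Delta_U=\deg\Delta_V$, then $U$ and $V$ are S-equivalent. If $A_V$ is cyclic, then so is $A_U$.
\end{lemma}

\begin{proof}
We have $\deg\Delta_U=\deg\Delta_V-2\dim\Q N$. If the degrees agree, then $N=0$ and Theorem \ref{trotter}(1) applies.

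If $\Lambda\to A_V$ is onto, the preimage of $N^\perp$ is an ideal whose quotient has no $\Z$--torsion. Such an ideal is principal, by Gauss's lemma. Hence $N^\perp$ and $N^\perp/N$ are cyclic.
\end{proof}

\subsection{Forms of genus one}\label{genusone}

Let $V$ be a $2\times2$ Seifert matrix and put $a=\det V$. Then
$$\Delta_V(t)=at^2+(1-2a)t+a,$$
and the quadratic form $V(x,x)$ has discriminant $1-4a$. Thus $V$ is algebraically slice exactly when $1-4a$ is a square. Otherwise $\Delta_V$ is irreducible and $\Q A_V$ is a simple $\Q\Lambda$--module.

In the irreducible case, $\Delta_V$ vanishes at a root of unity only if $a=1$. Up to congruence there are two matrices with $a=1$, those of the two trefoils. They are negatives of each other and their quadratic forms are definite.

\begin{example}\label{family}
Fix $k\ge1$. For $0\le j\le k$ let
$$V_j=\begin{pmatrix}3^j&(3^j+1)/2\\(3^j-1)/2&(3^j+3^{2k+1-j})/4\end{pmatrix}.$$
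Each of the associated quadratic forms has discriminant $-3^{2k+1}$. Each is rationally equivalent to $3^j(x^2+3y^2)$, and hence to $x^2+3y^2$. A rational equivalence between two of them has determinant $\pm1$, and after composing with a reflection it has determinant $1$. It then preserves the skew-symmetric parts as well. So the $V_j$ are rationally congruent, and the graph of a congruence is a metabolizer. Hence they are algebraically concordant.

On the other hand, $A_{V_j}/(t+1)A_{V_j}$ is presented by $V_j+V_j^T$ and is isomorphic to $\Z_{3^j}\oplus\Z_{3^{2k+1-j}}$. No two of the $V_j$ are S-equivalent. For $k=1$ these are the two matrices of Theorem \ref{answer}. That theorem therefore follows from Corollary \ref{cor}(1).

For $j>0$ the module $A_{V_j}$ is not cyclic. By Corollary \ref{cor}(2), a knot with this matrix is not concordant to any 2--bridge knot or to any knot of unknotting number one, although it is algebraically concordant to a twist knot.
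\end{example}

\begin{example}\label{reverse}
Consider the matrix $V=\left(\begin{smallmatrix}5&2\\1&11\end{smallmatrix}\right)$, an example going back to Trotter. A congruence from $V$ to $V^T$ is an automorphism of $5x^2+3xy+11y^2$ with determinant $-1$. Such automorphisms exist over $\Q$, but the only integral automorphisms are $\pm I$. Since $\det V=53$ is prime, $V$ and $V^T$ are algebraically concordant and not S-equivalent.

By Corollary \ref{cor}, \emph{no} knot with Seifert matrix $V$ is concordant to its reverse. Particular knots not concordant to their reverses were found in \cite{li1,na}.
\end{example}

\section{Casson--Gordon invariants}\label{cgsec}

\subsection{Basic theorems}

For a closed oriented 3--manifold $Y$ and $\alpha\colon H_1(Y)\to U(1)$, let $\rho(Y,\alpha)\in\mathbf R$ be the invariant of Atiyah, Patodi and Singer. We use three of its properties \cite{aps,le3}.

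\begin{itemize}
\item[(R1)] If $(Y,\alpha)$ bounds a compact oriented 4--manifold $(X,\alpha)$, then $\rho(Y,\alpha)=\sign X-\sign_\alpha X$. Here $Y$ may be disconnected.
\item[(R2)] If $Y'\to Y$ is the cyclic cover defined by a character $\theta$ of order $d$, then
$\rho(Y',\alpha)=\sum_{j=0}^{d-1}\big(\rho(Y,\alpha\theta^j)-\rho(Y,\theta^j)\big)$.
\item[(R3)] The invariant is continuous along any path of characters on which the dimension of the twisted homology $H_*(Y;\alpha)$ is constant.
\end{itemize}

All our characters factor through groups $\Z_q\times\Z$. For these, (R1) also holds when $X$ is a topological manifold. Indeed, $H_4(\Z_q\times\Z)$ is finite, so bordism invariance shows that twisted and untwisted signatures agree on closed topological 4--manifolds, and Novikov additivity applies.

We also need the following known congruence; compare \cite{ln}.

\begin{lemma}\label{congruence}
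Let $\Sigma$ be a rational homology sphere with linking form $\lambda$, and let $\chi=\lambda(x,\cdot)$. Then
$$\rho(\Sigma,e^{2\pi i\chi})\equiv\pm2\lambda(x,x)\pmod\Z,$$
where the sign depends only on conventions.
\end{lemma}

\begin{proof}
Let $\chi$ have order $q>1$. Write $\Sigma=\partial X$, where $X$ is obtained from $B^4$ by adding 2--handles with linking matrix $\Phi$. Let $\chi$ take the value $v_i/q$ on the $i$th meridian. Then $\Phi v\equiv0\pmod q$ and $\lambda(x,x)=\pm v^T\Phi v/q^2$.

Represent $v\in H_2(X)$ by a connected embedded surface $F$. The cover of $\Sigma$ defined by $\chi$ extends to a $q$--fold cyclic cover of $X$ branched along $F$. By the $G$--signature formula of \cite{cg2}, the invariant is, up to sign,
$$\sign X-\varepsilon-\frac{2(F\cdot F)(q-1)}{q^2},$$
where the integer $\varepsilon$ is an eigenspace signature of the branched cover. Since $F\cdot F=v^T\Phi v$ is divisible by $q$, this is congruent to $2v^T\Phi v/q^2$.
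\end{proof}

\subsection{Characters on Alexander modules}

Fix a prime $p$. A \emph{$p$--character} of a $\Lambda$--module $A$ is a homomorphism of groups $\chi\colon A\to\Q/\Z$ with $p^k\chi=0$ for some $k$. An integer $n>0$ is a \emph{period} of $\chi$ if $\chi$ vanishes on $(t^n-1)A$.

Suppose that $A$ is finitely generated and $(t-1)A=A$. Then $A/pA$ is a finitely generated torsion module over $\F_p[t,t^{-1}]$, so it is finite. Hence each $A/p^kA$ is finite, and every $p$--character has a period.

\begin{lemma}\label{extend}
If $B$ is a submodule of a finitely generated $\Lambda$--module $A$, then every $p$--character of $B$ extends to a $p$--character of $A$.
\end{lemma}

\begin{proof}
Suppose that $p^k\chi=0$. By the Artin--Rees lemma, $B\cap p^lA\subset p^kB$ for some $l$. So $\chi$ is defined on the subgroup $B/(B\cap p^lA)$ of $A/p^lA$. It extends because $\Q/\Z$ is divisible.
\end{proof}

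The extension may need a larger period, over which we have no control. For this reason we define an invariant that does not depend on the period.

Let $Y=Y(K)$ be 0--surgery on $K$, with cyclic covers $Y_n$ and $Y_\infty$. Then $H_1(Y_\infty)=A_K$ and
$$H_1(Y_n)=A_K/(t^n-1)A_K\oplus\Z,$$
where $\Z$ is generated by the preimage of a meridian. Let $\chi$ be a $p$--character of $A_K$ with period $n$. For $z\in U(1)$, let $\chi_z$ equal $e^{2\pi i\chi}$ on the first summand and send the generator of the second to $z$.

The bordism group $\Omega_3(\Z_{p^k}\times\Z)$ is finite. By (R1), the numbers $\rho(Y_n,\chi_z)$ are therefore rational with a common denominator. The dimension of $H_*(Y_n;\chi_z)$ is constant outside a finite set of $z$. By (R3), $\rho(Y_n,\chi_z)$ is a step function of $z$.

\begin{definition}
With $dz$ the Haar measure of total mass one, set
$$s_K(\chi)=\frac1n\int_{U(1)}\big(\rho(Y_n,\chi_z)-\rho(Y_n,0_z)\big)\,dz,$$
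where $0$ denotes the trivial character of $A_K$.
\end{definition}

By (R2), the integrand for the period $dn$ at $z^d$ is the sum of the integrands for the period $n$ at the points $\xi z$ with $\xi^d=1$. Hence $s_K(\chi)$ is independent of $n$. Clearly $s_K(0)=0$.

\begin{lemma}\label{additive}
$s_{K_1\#K_2}(\chi'\oplus\chi'')=s_{K_1}(\chi')+s_{K_2}(\chi'')$.
\end{lemma}

\begin{proof}
Glue $Y(K_1)\times[0,1]$ to $Y(K_2)\times[0,1]$ along the surgery solid tori at level $1$. This gives a cobordism from $Y(K_1)\sqcup Y(K_2)$ to $Y(K_1\#K_2)$. Pass to its $n$--fold cyclic cover, where $n$ is a common period.

For $z\ne1$ the solid torus has no twisted homology. All twisted homology of the cobordism then comes from the boundary, and its twisted signature is zero. Apply (R1). The untwisted signature cancels in the difference that defines $s$.
\end{proof}

\noindent\textbf{Notation.} Suppose that $K$ is concordant to $J$. Surgery along the concordance gives an integral homology cobordism $W$ from $Y(K)$ to $Y(J)$. Let $A$ be $H_1(W_\infty)$ modulo its $\Z$--torsion. This is a finitely generated $\Lambda$--module, and $(t-1)A=A$ since $H_1(W)=\Z$. Let
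$$i_K\colon A_K\to A,\qquad i_J\colon A_J\to A$$
be the maps induced by inclusion, with images $B_K$ and $B_J$.

\begin{theorem}\label{invariance}
For every $p$--character $\psi$ of $A$ we have $s_K(\psi i_K)=s_J(\psi i_J)$.
\end{theorem}

\begin{proof}
Choose a period $n$ of $\psi$ and $k\ge1$ with $p^k\psi=0$. Put $\zeta=e^{2\pi i/p^k}$. The character $\psi_T$, with $T$ an indeterminate, defines a finite free chain complex $C$ for the pair $(W_n,Y_n(K))$ over $\Z[\zeta][T,T^{-1}]$.

Reducing $C$ modulo $1-\zeta$ gives the chain complex of $(W_\infty,Y_\infty(K))$ with coefficients in $\F_p$, where $T=t^n$. Since $H_*(W,Y(K);\F_p)=0$, the map $t-1$ is onto on the homology of this reduced complex. That homology is therefore finite, and the reduced complex becomes acyclic over $\F_p(T)$.

The rank of a matrix cannot increase under reduction, so $C$ becomes acyclic over $\Q(\zeta)(T)$. It follows that $H_*(W_n,Y_n(K);\psi_z)=0$ for all but finitely many $z$. For these $z$ the twisted signature of $W_n$ vanishes. By (R1), the $\rho$--invariants of the two ends then differ by $\sign W_n$. The same is true with $0_z$ in place of $\psi_z$. Subtract and integrate.
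\end{proof}

\subsection{Genus one results}

\begin{lemma}\label{constant}
If $K$ has genus one and $\chi\ne0$ is a $p$--character with period $n$, then $\rho(Y_n,\chi_z)$ is independent of $z$.
\end{lemma}

\begin{proof}
Let $F$ be a genus one Seifert surface, and cap it off to a torus in $Y$. The difference of the two push-off maps $H_1(F)\to H_1(S^3-F)$ is an isomorphism. So the homology groups of the lifts of $F$ generate $A_K$. Hence $\chi$ is nontrivial on some lift $F'\subset Y_n$ of the torus, and consequently $H_*(F';\chi_z)=0$.

Let $Y'$ be $Y_n$ cut open along $F'$. The Mayer--Vietoris sequence gives $H_*(Y_n;\chi_z)\cong H_*(Y';\chi_z)$. Since $Y'$ lifts to $Y_\infty$, the restriction of $\chi_z$ to $Y'$ does not depend on $z$. By (R3), the step function $\rho(Y_n,\chi_z)$ is continuous, and so it is constant.
\end{proof}

\begin{theorem}\label{aperiodic}
Let $K$ be a genus one knot whose Alexander polynomial does not vanish at any root of unity. Let $p$ be odd and let $m\ne0$ be a $p$--character of $A_K$. Then $s_K(\chi+m)\ne s_K(\chi)$ for some $p$--character $\chi$.
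\end{theorem}

\begin{proof}
Choose $k\ge2$ with $p^km=0$, and choose $n$ so that $t^n$ acts trivially on $A_K/p^kA_K$. The $n$--fold branched cover $\Sigma_n$ is a rational homology sphere with first homology $A_K/(t^n-1)A_K$. Let $G$ be the $p$--primary part of this group. The linking form $\lambda$ identifies $G$ with the group of $p$--characters of period $n$, which contains $m$. Since $A_K$ is torsion free and $A_K/pA_K\ne0$,
$$|G|\ge|A_K/p^kA_K|\ge p^k\ge9.$$

The manifold $\Sigma_n$ is obtained from $Y_n$ by surgery on the preimage of the meridian, and $\chi_1$ extends over the trace of this surgery. By (R1), $\rho(Y_n,\chi_1)\equiv\rho(\Sigma_n,e^{2\pi i\chi})$ modulo $\Z$. Lemmas \ref{congruence} and \ref{constant} now give
$$n\,s_K(x)+c\equiv\pm2\lambda(x,x)\pmod\Z\qquad\text{for all nonzero }x\in G,$$
where $c=\int\rho(Y_n,0_z)\,dz$ does not depend on $x$.

Suppose that $s_K(x+m)=s_K(x)$ for all $x\in G$. Then $4\lambda(x,m)=-2\lambda(m,m)$ for every $x$ other than $0$ and $-m$. Since $p$ is odd and $\lambda$ is nonsingular, $x\mapsto4\lambda(x,m)$ is a nonzero homomorphism. It takes any given value on at most a third of $G$. Thus $|G|-2\le|G|/3$, which contradicts $|G|\ge9$.
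\end{proof}

\section{Properties of metabolizers}

This section proves the necessity of the condition in Theorem \ref{main}.

\begin{theorem}\label{necessary}
If $K$ has genus one, is not algebraically slice, and is concordant to $J$, then $A_K$ is a reduction of $A_J$.
\end{theorem}

\subsection{Metabolizers}

For now let $K$ and $J$ be any concordant knots. Extend $i_K$ and $i_J$ over $\Q$ and set
$$M=\{(x,y)\in\Q A_K\oplus\Q A_J\mid i_Kx=i_Jy\}.$$
It is standard that $M=M^\perp$ for the form $\beta_K\oplus-\beta_J$; see \cite{ke} or \cite[Theorem 4.4]{cot}.

\begin{lemma}\label{perp}
In $\Q A_K$ we have $i_K^{-1}(\Q B_J)=(\ker i_K)^\perp$. In particular, $\beta_K$ vanishes on $\ker i_K$. The same statements hold with $K$ and $J$ exchanged.
\end{lemma}

\begin{proof}
The left side is the projection of $M$ to $\Q A_K$. An element $x$ is orthogonal to this projection exactly when $(x,0)\in M^\perp=M$, that is, when $i_Kx=0$.
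\end{proof}

The next result is our version of \cite[Theorem 4.1]{li3}. Note that it applies to all $p$--characters of $A_K$.

\begin{theorem}\label{cosets}
Suppose that $i_K$ is injective, and identify $A_K$ with $B_K$. Let $M_0$ be the group of $p$--characters of $A_K$ that vanish on $B_K\cap B_J$. Then $s_K$ is constant on each coset of $M_0$.
\end{theorem}

\begin{proof}
Let $\chi$ be a $p$--character of $A_K$ and let $m\in M_0$. By Lemma \ref{extend}, $\chi$ extends to a $p$--character $\psi$ of $A$. The character $m$ extends to $B_K+B_J$ so as to vanish on $B_J$, and then to a $p$--character $\mu$ of $A$. By Theorem \ref{invariance},
\[s_K(\chi+m)=s_J((\psi+\mu)i_J)=s_J(\psi i_J)=s_K(\chi).\qedhere\]
\end{proof}

\subsection{Self-dual lattices}

A \emph{lattice} in $\Q A_K$ is a finitely generated $\Lambda$--submodule $L$ that spans it over $\Q$. Put
$$L^\#=\{y\in\Q A_K\mid\beta_K(L,y)\subset\mathcal S\},$$
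and call $L$ \emph{self-dual} if $L^\#=L$. Since the integral Blanchfield form is nonsingular, $A_K$ is self-dual.

\begin{lemma}\label{lattice}
Let $K$ be a genus one knot that is not algebraically slice, with $\Delta_K\ne t^2-t+1$. Let $L\subset\Q A_K$ be a self-dual lattice. Suppose that for each odd prime $p$, the function $s_K$ on $p$--characters is invariant under translation by those that vanish on $A_K\cap L$. Then $L=A_K$.
\end{lemma}

\begin{proof}
The module $D=A_K/(A_K\cap L)$ is annihilated by a positive integer, so it is finite. By Theorem \ref{aperiodic} it has no nonzero $p$--character for odd $p$. Thus $D$ is a 2--group. We claim that $D=0$. Let $a$ be as in Section \ref{genusone}.

If $a$ is even, then $\Delta_K\equiv t\pmod2$. Hence $A_K=2A_K$ and $D=0$.

If $a$ is odd, then $\Delta_K\equiv t^2+t+1\pmod2$. The ring $\Z_{(2)}[t,t^{-1}]/(\Delta_K)$ is then a discrete valuation ring with uniformizer $2$, and $\Q A_K$ is one-dimensional over its fraction field. So $L_{(2)}=2^e(A_K)_{(2)}$ for some integer $e$.

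Suppose that $e>0$. Then $cL\subset2A_K$ for some odd integer $c$, and therefore $\frac c2A_K\subset L^\#=L$. This gives $e\le-1$, a contradiction. Hence $e\le0$ and $D=D_{(2)}=0$.

We have shown that $A_K\subset L$. Taking duals gives $L\subset A_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
The module $\Q A_K$ is simple and its form is nonzero. By Lemma \ref{perp}, $i_K$ is injective and $\Q B_K\subset\Q B_J$. Identify $\Q A_K$ with $\Q B_K$. Then $L=B_J\cap\Q A_K$ is a lattice.

Let $N$ be the kernel of $i_J\colon A_J\to A$. By Lemma \ref{perp}, $N\subset N^\perp$ and $N^\perp=i_J^{-1}(L)$. So $i_J$ induces an isomorphism $N^\perp/N\to L$. It is an isometry because $M\subset M^\perp$. It remains to show that $L$ is isometric to $A_K$.

We first check that $L$ is self-dual. Since $\beta_J$ takes values in $\mathcal S$, we have $L\subset L^\#$. Given $y\in L^\#$, consider the homomorphism
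$$N^\perp\to\mathcal S\subset\Q(t)/\Lambda,\qquad x\mapsto\beta_K(i_Jx,y).$$
The obstruction to extending it over $A_J$ lies in
$$\operatorname{Ext}^1_\Lambda(A_J/N^\perp,\Q(t)/\Lambda)\cong\operatorname{Ext}^2_\Lambda(A_J/N^\perp,\Lambda).$$
The ring $\Lambda$ is regular of dimension two, and each of its maximal ideals contains a prime integer. Since $A_J/N^\perp$ has no $\Z$--torsion, the Auslander--Buchsbaum formula shows that it has projective dimension at most one. So the obstruction vanishes.

The extension has the form $\beta_J(\cdot,y')$ for some $y'\in A_J$. It vanishes on $N$, so $y'\in N^\perp$. Now $y-i_Jy'$ is orthogonal to $L$, and hence $y=i_Jy'\in L$.

Suppose that $\Delta_K\ne t^2-t+1$. Since $A_K\cap L=B_K\cap B_J$, Theorem \ref{cosets} and Lemma \ref{lattice} give $L=A_K$.

If $\Delta_K=t^2-t+1$, then $\Lambda/(\Delta_K)$ is the ring of Eisenstein integers, a principal ideal domain. So $L=uA_K$ for some $u$ in its fraction field. Self-duality makes the positive rational number $u\bar u$ a unit of this ring. Hence $u\bar u=1$, and multiplication by $u$ is an isometry from $A_K$ to $L$.
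\end{proof}

\section{Construction of concordances}

The proof of Theorem \ref{main} is completed by the following result. It holds for every knot and uses only standard constructions with bands.

\begin{theorem}
If $A_K$ is a reduction of $A_V$, then $K$ is smoothly concordant to a knot with a Seifert matrix S-equivalent to $V$.
\end{theorem}

\begin{proof}
We may assume that $\det V\ne0$, and we use the notation of Theorem \ref{trotter}(2). Let $A_K\cong N^\perp/N$. Neither $A_V/N^\perp$ nor $N^\perp/N$ has $\Z$--torsion, so $N=A_V\cap\Q N$ and $N^\perp=A_V\cap\Q N^\perp$.

Put $H_0=H\cap\Q N$ and $H_1=H\cap\Q N^\perp$. These are $\gamma$--invariant direct summands of the group $H$, and $H_1$ is the $\omega$--orthogonal complement of $H_0$. It follows that
$$V(H_0,H_1)=V(H_1,H_0)=0,$$
and that $V$ induces a Seifert form $U$ on $H_1/H_0$. Localization is exact, so $A_U$ is isometric to $N^\perp/N$. Hence $U$ is S-equivalent to a Seifert form of $K$.

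Choose an $\omega$--orthogonal decomposition
$$H=H'\oplus\langle x_1,y_1,\dots,x_h,y_h\rangle,$$
where the $x_i,y_i$ are a symplectic basis of the second summand and the $x_i$ span $H_0$. Then $V$ restricts to $U$ on $H'$, and each $x_i$ pairs trivially on both sides with $H'$ and with every $x_j$.

We next arrange that $U$ is the form of a Seifert surface for $K$. Two elementary enlargements of one matrix have a common enlargement, obtained by performing both. By induction, S-equivalent matrices have congruent iterated enlargements. Every elementary enlargement of the form of a Seifert surface is realized by adding a tube. So some iterated enlargement of $U$ is the form of a Seifert surface $F$ for $K$. Perform the same enlargements on $V$, with zero entries against all $x_i$ and $y_i$. This preserves the S-equivalence class of $V$ and the properties of the decomposition.

Now attach $h$ pairs of bands to $F$, with cores $x_i$ and $y_i$, by boundary connected sum with standard punctured tori. Take the bands $x_i$ untwisted, with cores forming an unlink split from $F$. The form of the new surface differs from $V$ by a symmetric matrix, each of whose nonzero entries involves some $y_i$. We correct these entries by twisting the bands $y_i$ and clasping them with the other bands.

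Let $J$ be the boundary of the resulting surface. It has Seifert form $V$. Cutting the $h$ bands $y_i$ changes $J$ into the split union of $K$ and an $h$--component unlink. These saddle moves, followed by capping off the unlink, form a concordance from $J$ to $K$.
\end{proof}

\section{Connected sums}

Let $K=K_1\#\cdots\#K_r$ be as in Theorem \ref{sums}, and let $J$ be concordant to $K$. The map $i_K$ may now have a kernel. However, each $\Q A_{K_i}$ is simple with nonzero form, so Lemma \ref{perp} shows that $i_K$ is injective on each $A_{K_i}$. Identify $A_{K_i}$ with its image $B_i\subset A$. Lemma \ref{additive} and Theorem \ref{invariance} give
\begin{equation}\label{functional}
\sum_{i=1}^r s_{K_i}(\psi|B_i)=s_J(\psi i_J)
\end{equation}
for every prime $p$ and every $p$--character $\psi$ of $A$. We separate the terms by taking finite differences, as in the classical proof of the Darmois--Skitovich theorem.

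\begin{lemma}\label{partner}
Suppose that $\Delta_{K_i}\ne t^2-t+1$ and $\Q B_i\not\subset\Q B_J$. Then there is exactly one $j\ne i$ with $\Q B_j=\Q B_i$, and $K_i$ and $K_j$ cancel.
\end{lemma}

\begin{proof}
Let $I=\{j\mid\Q B_j=\Q B_i\}$. The kernel of $\bigoplus_{j\in I}\Q A_{K_j}\to\Q B_i$ has dimension $2|I|-2$. The Blanchfield form vanishes on it, so its dimension is at most $|I|$. Hence $|I|\le2$.

Put $B=\sum_{j\in I}B_j$. For a $p$--character $\chi$ of $B$ put
$$f(\chi)=\sum_{j\in I}s_{K_j}(\chi|B_j).$$
We claim that $f=0$. Since $\Q B$ is simple, $B$ meets $B_J$ trivially, and it meets $B_l$ trivially for each $l\notin I$. Fix a $p$--character $\eta$ of $B$. By Lemma \ref{extend}, it has an extension $\eta_J$ to $A$ that vanishes on $B_J$. It also has, for each $l\notin I$, an extension $\eta_l$ that vanishes on $B_l$.

For a function $\phi$ of characters, write $(\delta_\mu\phi)(\psi)=\phi(\psi+\mu)-\phi(\psi)$. Apply the commuting operators $\delta_{\eta_J}$ and $\delta_{\eta_l}$, $l\notin I$, to \eqref{functional}. This kills the right side and every term with index outside $I$. Every $p$--character of $B$ extends to $A$, so we obtain $\delta_\eta^{\,r-|I|+1}f=0$. The function $k\mapsto f(k\eta)$ on $\Z$ is therefore a polynomial. It is also periodic, so it is constant. Thus $f(\eta)=f(0)=0$, as claimed.

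Suppose that $I=\{i\}$. Then $s_{K_i}$ vanishes on all $p$--characters. Nonzero $p$--characters exist whenever $p$ does not divide the leading coefficient of $\Delta_{K_i}$. Taking $p$ odd, this contradicts Theorem \ref{aperiodic}.

So $I=\{i,j\}$ for some $j\ne i$. The Blanchfield form vanishes on the kernel of $\Q A_{K_i}\oplus\Q A_{K_j}\to\Q B$. Therefore $\beta_{K_j}=-\beta_{K_i}$ on $\Q B$, and $B_j$ is a self-dual lattice in $\Q A_{K_i}$.

Let $\chi$ and $m$ be $p$--characters of $B_i$, with $m$ vanishing on $B_i\cap B_j$. Extend $\chi$ to $B$, and extend $m$ to $B$ by zero on $B_j$. The identity $f=0$ gives $s_{K_i}(\chi+m)=s_{K_i}(\chi)$. By Lemma \ref{lattice}, $B_j=B_i$. By Theorem \ref{trotter}(1), $K_i$ is S-equivalent to $-K_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums}]
For (1), take $J$ to be the unknot. Lemma \ref{partner} partitions the summands whose polynomial is not $t^2-t+1$ into cancelling pairs. Each remaining summand has the Seifert form of one of the two trefoils. Only these summands contribute to the jump of the signature function at $e^{\pi i/3}$. That jump vanishes for a slice knot, so the two forms occur equally often.

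For (2), Lemma \ref{partner} shows that $\Q B_i\subset\Q B_J$ whenever $\Delta_{K_i}\ne t^2-t+1$. By Lemma \ref{perp}, $\ker i_K$ is orthogonal to each such $\Q A_{K_i}$. So it lies in the sum of the modules of the remaining summands.

Since no two summands cancel, the remaining ones all have the Seifert form of the same trefoil. The quadratic form of their sum is therefore definite. By Lemma \ref{perp} and Theorem \ref{trotter}(2), the Seifert form vanishes on $\ker i_K$. Hence $\ker i_K=0$.

Lemma \ref{perp} now gives $\Q A_K\cong\Q B_K\subset\Q B_J$. Since $\Q B_J$ is a quotient of $\Q A_J$, the polynomial $\Delta_K$ divides $\Delta_J$. Thus $2g(J)\ge\deg\Delta_J\ge2r$. As $g(K)=r$, we conclude that $g_c(K)=r$.
\end{proof}

\begin{example}
Let $K_1$ and $K_2$ be any knots having the two matrices of Theorem \ref{answer}. For every $n\ge1$ the knot $n(K_1\#{-K_2})$ is algebraically slice. No two of its summands cancel, by Example \ref{family} and a comparison of signatures. Its concordance genus is therefore $2n$.
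\end{example}

\end{document}
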